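\documentclass[11pt,reqno]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathtools,enumitem}
\usepackage{times}
\usepackage[compact]{titlesec}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

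\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{{\bf Exact Boundary Controllability for the Ideal Magneto-hydrodynamic Equations with Nonzero Flux}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We determine which states of the ideal incompressible MHD system can be joined by a control acting on a part of the boundary. In a duct of any dimension, two states can be joined, in any time and with no bulk force, if and only if their magnetic fields carry the same flux. For the square, this answers a question of Kukavica, Novack, and Vicol. The analogous statement, with finitely many fluxes, holds in every smooth bounded domain, provided that the controlled set meets each boundary component and that the normal traces of the data are compactly supported in it. Neither proviso can be omitted.
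\end{abstract}

\section{Introduction}
Let $\Omega\subset\R^d$, where $d\geq2$, be a bounded connected Lipschitz domain with outer unit normal $n$. The velocity $u$, the magnetic field $B$, and the total pressure $p$ of an ideal, perfectly conducting fluid in $\Omega$ obey the magneto-hydrodynamic (MHD) equations
\begin{subequations}\label{eq:mhd}
\begin{align}
\partial_t u+u\cdot\nabla u-B\cdot\nabla B+\nabla p&=0\\
\partial_t B+u\cdot\nabla B-B\cdot\nabla u&=0\label{eq:induction}\\
\Div u=\Div B&=0\,.
\end{align}
\end{subequations}
We fix a real number $r>d/2+1$. By a solution on $[0,T]$ we mean a pair $(u,B)\in C([0,T];H^r(\Omega))$ which satisfies the equations with some $\nabla p\in L^\infty(0,T;H^{r-1}(\Omega))$.

\subsection{Main result and comments}
The control acts on a relatively open set $\Gamma\subset\partial\Omega$, and the remainder $\Sigma=\partial\Omega\setminus\Gamma$ is a wall. The data are fields $u_0,B_0,u_1,B_1\in H^r(\Omega)$ with
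\begin{equation}\label{eq:data}
\Div u_i=\Div B_i=0\quad\text{in }\Omega\,,\qquad u_i\cdot n=B_i\cdot n=0\quad\text{on }\Sigma\,,\qquad i=0,1\,.
\end{equation}
The problem is to find a solution of \eqref{eq:mhd} such that
\begin{subequations}\label{eq:goal}
\begin{align}
u\cdot n=B\cdot n&=0\quad\text{on }[0,T]\times\Sigma\label{eq:wall}\\
(u,B)|_{t=0}&=(u_0,B_0)\label{eq:start}\\
(u,B)|_{t=T}&=(u_1,B_1)\,.
\end{align}
\end{subequations}
As usual, the controls are read off as the traces of the solution on $\Gamma$.

For the Euler equations, this problem was solved by Coron \cite{Coron} in two dimensions and by Glass \cite{Glass} in three. Rissel and Wang \cite{RW} treated MHD in a planar duct at the price of an additional force in \eqref{eq:induction}. Kukavica, Novack, and Vicol \cite{KNV} removed this force in the square, controlled from the two vertical sides, when $\int B_0^1=\int B_1^1=0$. They observed that $\int B^1$ is conserved and asked whether $\int B_0^1=\int B_1^1$ is enough. They also asked about other domains and higher dimensions. Rissel \cite{Rissel} then obtained interior controllability in doubly connected planar domains and boundary controllability in simply connected ones, again for vanishing flux, and he restated the question of nonzero flux as an open problem. Kukavica and O\.za\'nski \cite{KO} treated domains in two and three dimensions, allowing boundaries of Sobolev regularity. The boundary results in \cite{Rissel,KO} assume that the data extend to divergence-free fields tangent to the boundary of a larger domain. Moreover, the trajectories in \cite{KNV,Rissel,KO} all pass through a state with $B=0$ in $\Omega$, which confines these methods to data whose conserved fluxes vanish. For approximate controllability on the torus, see \cite{DRX}.

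We work in either of the following settings.
\begin{enumerate}[label=(\Alph*)]
\item \emph{Ducts:} $\Omega=(0,1)\times D$ and $\Gamma=\{0,1\}\times D$, where $D\subset\R^{d-1}$ is bounded, open, and connected, with smooth boundary.
\item \emph{Smooth domains:} $\partial\Omega$ is smooth, and $\Gamma$ is the interior of a compact smooth $(d-1)$-dimensional submanifold of $\partial\Omega$, with or without boundary. The set $\Gamma$ meets every connected component of $\partial\Omega$.
\end{enumerate}
Denote by $\cQ$ the space of fields $Q\in C^\infty(\overline\Omega;\R^d)$ which are curl-free in $\Omega$ and parallel to $n$ on $\Gamma$.

\begin{theorem}\label{th:main}
Let $u_0,B_0,u_1,B_1\in H^r(\Omega)$ satisfy \eqref{eq:data}. In the case \textup{(B)}, assume also that their normal components are supported in a compact subset of $\Gamma$. Let $T>0$ be arbitrary. Then \eqref{eq:mhd} has a solution $(u,B)\in C([0,T];H^r(\Omega))$ satisfying \eqref{eq:goal} if and only if
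\begin{equation}\label{eq:flux}
\int_\Omega B_0\cdot Q\,dx=\int_\Omega B_1\cdot Q\,dx\qquad\text{for all }Q\in\cQ\,.
\end{equation}
In the case \textup{(A)}, the condition \eqref{eq:flux} is equivalent to
\begin{equation}\label{eq:mean}
\int_\Omega B_0^1\,dx=\int_\Omega B_1^1\,dx\,.
\end{equation}
\end{theorem}

The choice $d=2$ and $D=(0,1)$ answers the question in \cite{KNV}. There is no smallness assumption and no loss of regularity, and the data are not assumed to be extendable.

The necessity of \eqref{eq:flux} is a short computation. Set $(u\wedge B)_{ij}=B^iu^j-u^iB^j$ and $(\Div A)^i=\partial_jA_{ij}$, with summation over repeated indices, so that
\begin{equation}\label{eq:wedge}
\Div(u\wedge B)=u\cdot\nabla B-B\cdot\nabla u+B\Div u-u\Div B\,.
\end{equation}
Since $u\wedge B$ is antisymmetric and $\nabla Q$ is symmetric, a solution of \eqref{eq:mhd} and \eqref{eq:wall} satisfies
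\begin{equation}\label{eq:conserved}
\frac{d}{dt}\int_\Omega B\cdot Q=-\int_{\partial\Omega}\bigl((u\cdot n)(B\cdot Q)-(B\cdot n)(u\cdot Q)\bigr)=0\,,\qquad Q\in\cQ\,.
\end{equation}
Indeed, the integrand vanishes on $\Sigma$ by \eqref{eq:wall}, and on $\Gamma$ because $Q$ is parallel to $n$.

In a duct, every loop is homotopic to a loop in $\Gamma$. Hence $\cQ$ consists of the gradients $\nabla q$ with $q$ equal to constants $c_0$ and $c_1$ on the two ends. The flux of $B_i$ through a cross-section does not depend on $x_1$, so $\int_\Omega B_i\cdot\nabla q=(c_1-c_0)\int_\Omega B_i^1$. This proves the last assertion of the theorem. In general, $\int_\Omega B_i\cdot Q$ depends only on the class of $Q$ in the relative cohomology $H^1(\overline\Omega,\overline\Gamma)$, so \eqref{eq:flux} amounts to finitely many conditions. If $\Omega$ is simply connected, they say that $B_0$ and $B_1$ have the same flux through each component of $\Gamma$. For instance, any two states in a ball which are tangent to the sphere can be joined through an arbitrarily small patch.

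Both restrictions in the case (B) are needed. Suppose first that $\Gamma$ misses a component $\Sigma_0$ of $\partial\Omega$. The flow of $u$ preserves $\Sigma_0$, and \eqref{eq:induction} is a linear ODE for $B$ along its trajectories. Thus from $B_0=0$ one reaches only fields which vanish on $\Sigma_0$. On the other hand, every $B_1=\Div A$, with $A$ antisymmetric and zero on $\partial\Omega$, satisfies \eqref{eq:flux}, and such a field need not vanish on $\Sigma_0$. Without the support condition, even local existence may fail.

\begin{proposition}\label{prop:counter}
Let $d=2$, and suppose that $\Omega$ and $\Gamma$ are as in \textup{(B)} and coincide in the unit disk with $\{x_2>0\}$ and $\{x_1>0,\ x_2=0\}$. There exist $u_0,B_0\in H^r(\Omega)$ satisfying \eqref{eq:data} such that \eqref{eq:mhd}, \eqref{eq:wall}, and \eqref{eq:start} have no solution in $C([0,T];H^r(\Omega))$ for any $T>0$.
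\end{proposition}

We do not characterize the controllable data whose normal components reach the edge of $\Gamma$.

We deduce Theorem~\ref{th:main} from a result on interior controllability. From now on, $M\subset\R^d$ denotes a bounded connected open set with smooth boundary, and a field on $M$ is called \emph{tangent} if its normal component vanishes on $\partial M$. We allow the data to have sources, which will absorb the flux leaving $\Omega$.

\begin{theorem}\label{th:interior}
Let $\omega$ be a relatively open subset of $\overline M$ which meets every component of $\partial M$. Let $u_0,B_0,u_1,B_1\in H^r(M)$ be tangent fields whose divergences belong to $H^r(M)$, and assume that $B_0-B_1$ is orthogonal in $L^2(M)$ to all smooth curl-free fields on $\overline M$. Then, for every $T>0$, there are a field $f\in L^\infty(0,T;H^r)$ and an antisymmetric matrix field $A\in L^\infty(0,T;H^{r+1})$ with $An=0$ on $\partial M$, both supported in a compact subset of $\omega$, such that
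\begin{subequations}\label{eq:forced}
\begin{align}
\partial_t u+u\cdot\nabla u-B\cdot\nabla B+\nabla p&=f\\
\partial_t B+\Div(u\wedge B)&=\Div A
\end{align}
\end{subequations}
has a tangent solution $(u,B)\in C([0,T];H^r(M))$ joining $(u_0,B_0)$ to $(u_1,B_1)$. At every time, $\Div B=\Div B_0$, and $\Div u$ is a convex combination of $\Div u_0$ and $\Div u_1$.
\end{theorem}

For divergence-free data, \eqref{eq:forced} is the incompressible MHD system with localized forces. In that case Theorem~\ref{th:interior} answers, in Sobolev rather than H\"older spaces, the two problems posed in \cite[Section~1.1]{Rissel}, on nonzero flux and on the optimal hypothesis on $\omega$. That $\omega$ has to meet every boundary component follows as above.

\subsection{Simplifications and setup}\label{ss:setup}
It suffices to prove Theorem~\ref{th:interior} when
\begin{equation}\label{eq:small}
T=1\,,\qquad \varepsilon:=\sum_{i=0,1}\bigl(\|u_i\|_{H^r}+\|B_i\|_{H^r}+\|\Div u_i\|_{H^r}+\|\Div B_i\|_{H^r}\bigr)\ll1\,.
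\end{equation}
Indeed, a solution of \eqref{eq:forced} on $[0,1]$ yields the solution $(\lambda^{-1}u,\lambda^{-1}B,\lambda^{-2}p,\lambda^{-2}f,\lambda^{-2}A)(t/\lambda,x)$ on $[0,\lambda]$. Applying the case \eqref{eq:small} to the data multiplied by $\lambda$, we can therefore join arbitrary data in any sufficiently short time $\lambda$. Given $T$, we take $\lambda=T/k$ with $k$ large, join $(u_0,B_0)$ to itself $k-1$ times, and then join it to $(u_1,B_1)$.

We write $(\curl v)_{ij}=\partial_iv^j-\partial_jv^i$. Recall that $H^{r-1}$ and $H^r$ are algebras and that $H^r\subset C^1$. Besides the regularity theory for the Neumann problem, we use the following standard facts, in which non-integer exponents are obtained by interpolation.

\smallskip\noindent\emph{Hodge decomposition} (\cite{Schwarz}, \cite[Chapter~5, Section~9]{Taylor}). There is an orthogonal splitting
\[
L^2(M;\R^d)=\nabla H^1(M)\oplus\cH\oplus L_0\,.
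\]
Here $\cH\oplus L_0$ is the space of divergence-free tangent fields, and $\cH$ is the finite-dimensional space of those which are also curl-free. The elements of $\cH$ are smooth on $\overline M$. The orthogonal projections $P$ onto $\cH\oplus L_0$ and $P_0$ onto $L_0$ are bounded on $H^s$ for $s\geq0$, and $\curl Pv=\curl P_0v=\curl v$. If $A\in H^1$ is antisymmetric and $An=0$ on $\partial M$, then $\Div A\in L_0$. Conversely, there is a linear map $\cR$ from $L_0$ to antisymmetric matrix fields with
\begin{equation}\label{eq:potential}
\Div\cR b=b\,,\qquad(\cR b)n|_{\partial M}=0\,,\qquad\|\cR b\|_{H^{s+1}}\lesssim\|b\|_{H^s}\,,\qquad s\geq0\,.
\end{equation}
Tangent fields $v\in H^r$ satisfy
\begin{equation}\label{eq:divcurl}
\|v\|_{H^r}\lesssim\|\curl v\|_{H^{r-1}}+\|\Div v\|_{H^{r-1}}+\|v\|_{L^2}\,.
\end{equation}
In this notation, the orthogonality hypothesis of Theorem~\ref{th:interior} reads $B_0-B_1\in L_0$.

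\smallskip\noindent\emph{Transport} (\cite[Theorem~3.19]{BCD}, after extension to $\R^d$). Let $V\in L^\infty(0,T;H^r(M))$ be tangent, let $1\leq s\leq r$, and let $G\in L^1(0,T;H^s)$. For any value $z(t_0)\in H^s$, the equation $\partial_tz+V\cdot\nabla z=G$ has a solution in $C([0,T];H^s)$. It is unique in $L^\infty(0,T;H^1)$ and satisfies
\begin{equation}\label{eq:transport}
\|z(t)\|_{H^s}\leq C\Bigl(\|z(t_0)\|_{H^s}+\Bigl|\int_{t_0}^t\|G\|_{H^s}\Bigr|\Bigr)\,,
\end{equation}
where $C$ depends on $V$ only through an upper bound for $\int_0^T\|V\|_{H^r}$. The same holds on a flat torus.

\smallskip\noindent\emph{Change of variables.} For a diffeomorphism $\Psi$, the Piola transform $\Psi^\sharp v=\det(D\Psi)(D\Psi)^{-1}(v\circ\Psi)$ preserves tangency to the boundary and satisfies $\Div\Psi^\sharp v=\det(D\Psi)(\Div v)\circ\Psi$.

\subsection{Outline}
The proof has three steps, carried out in Sections~\ref{ss:first}, \ref{ss:second}, and~\ref{ss:third}.
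\begin{enumerate}
\item We reduce Theorem~\ref{th:main} to Theorem~\ref{th:interior} by extending the data to a larger domain. In a duct this is done by reflection, as in \cite{KNV}. In a smooth domain a tangent extension need not exist, since a trajectory of $u_0$ or $B_0$ running from $\Sigma$ into $\Gamma$ would have to stay on the boundary of the larger domain. We therefore first let the fluid evolve for a short time while the wall near the edge of $\Gamma$ is pushed outward.
\item We control a linear system with frozen coefficients near a flow $\bar u$ which carries every point through $\omega$. This is the return method \cite{Coron,Glass}. Cutting the state into pieces and removing each one as it visits $\omega$ is an idea used in \cite{CMS,KO}. A field with nonzero flux cannot be removed, and the pieces do not stay localized, because the system has two characteristic velocities and a nonlocal pressure. The main point is Lemma~\ref{lem:approx}: what leaks out of a piece is small in the \emph{top} norm $H^r$. A Neumann series then corrects the error.
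\item We solve the nonlinear problem by a fixed point argument.
\end{enumerate}
Proposition~\ref{prop:counter} is proved in Section~\ref{sec:counter}.

\section{Proof of Theorem~\ref{th:main}}
\subsection{First step: extensions and local existence with a moving wall}\label{ss:first}
For $M\supset\Omega$, put $\omega=\overline M\setminus\overline\Omega$ and $O=M\setminus\overline\Omega$. We call $M$ an \emph{enlargement} of $\Omega$ if $\Gamma=\partial\Omega\cap M$, if $\omega$ meets every component of $\partial M$, and if every point of $\overline O$ has arbitrarily small neighborhoods whose intersection with $O$ is connected. A field on $\Omega$ is \emph{extendable} to $M$ if it is the restriction of a tangent field in $H^r(M)$ whose divergence belongs to $H^r(M)$ and has compact support in $\omega$.

\begin{lemma}[Extension in a duct]\label{lem:duct}
In the case \textup{(A)}, there is an enlargement to which all data satisfying \eqref{eq:data} are extendable.
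\end{lemma}

\begin{proposition}[Pushing the wall]\label{prop:wall}
In the case \textup{(B)}, there are enlargements $M_\tau$, defined for small $\tau>0$ and depending only on $\Omega$ and $\Gamma$, with the following property. If $(u_0,B_0)$ is as in Theorem~\ref{th:main} and $\tau$ is sufficiently small, then \eqref{eq:mhd}, \eqref{eq:wall}, and \eqref{eq:start} have a solution on $[0,\tau]$ such that $u(\tau)$ and $B(\tau)$ are extendable to $M_\tau$.
\end{proposition}

\begin{lemma}[Matching the fluxes]\label{lem:match}
If $B_0$ and $B_1$ satisfy \eqref{eq:flux} and are extendable to an enlargement $M$, then the extensions can be chosen so that their difference belongs to $L_0$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:main}, assuming Theorem~\ref{th:interior}]
Necessity was shown in \eqref{eq:conserved}, so assume \eqref{eq:flux}. Suppose first that all four fields are extendable to one enlargement $M$. By Lemma~\ref{lem:match}, Theorem~\ref{th:interior} applies in $M$. The controls, as well as $\Div u$ and $\Div B$, vanish in $\Omega$, and $\Sigma\subset\partial M$. By \eqref{eq:wedge}, the restriction of the solution to $\Omega$ satisfies \eqref{eq:mhd} and \eqref{eq:goal}. Together with Lemma~\ref{lem:duct}, this settles the case (A).

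In the case (B), apply Proposition~\ref{prop:wall} to $(u_0,B_0)$ and to $(-u_1,-B_1)$, with the same $\tau<T/2$. The symmetry $(u,B,p)(t)\mapsto(-u,-B,p)(T-t)$ turns the second solution into a solution on $[T-\tau,T]$ ending at $(u_1,B_1)$. The states at the times $\tau$ and $T-\tau$ are extendable to $M_\tau$, and they satisfy \eqref{eq:flux} by \eqref{eq:conserved}. We join them as in the previous paragraph.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:duct}]
Write $x=(x_1,x')$. Let $\varrho\in C^\infty(\R^{d-1})$ be positive in $D$ and negative outside $\overline D$, with $\nabla\varrho\neq0$ on $\partial D$. Let $\mu\geq0$ be a smooth function which vanishes on $[-1,2]$, has nonzero derivative elsewhere, and tends to $\infty$ at $\pm\infty$. Then $M=\{\varrho(x')>\mu(x_1)\}$ is smooth, bounded, and connected, and it coincides with $\R\times D$ for $-1\leq x_1\leq2$. Each point of $\Sigma$ is joined within $\partial M$ to a point with $x_1=-1$. Thus $M$ is an enlargement.

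Let $v=(v^1,v')$ be one of the data. Fix an integer $J\geq r+1$, distinct $\lambda_0,\ldots,\lambda_J\in(0,1]$, and numbers $c_k$ with $\sum_kc_k(-\lambda_k)^j=1$ for $0\leq j\leq J$. For $-1<x_1<0$, set
\[
v^1(x)=\sum_kc_k\,v^1(-\lambda_kx_1,x')\,,\qquad v'(x)=-\sum_kc_k\lambda_k\,v'(-\lambda_kx_1,x')\,,
\]
and reflect in the same way across $x_1=1$. The resulting field is in $H^r((-1,2)\times D)$, divergence-free, and tangent to the lateral boundary. Let $\vartheta\in C_c^\infty((-1,2))$ be equal to $1$ near $[0,1]$. Then $\vartheta(x_1)v$ is the desired extension, since its divergence is $\vartheta'v^1\in H^r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wall}]
We regard a large cube containing $\overline\Omega$ as a flat torus $\T^d$. For a small $\epsilon>0$, we use the coordinates $x+\nu n(x)$, with $x\in\partial\Omega$ and $|\nu|<4\epsilon$. Let $\rho_0\in C^\infty(\T^d)$ be equal to $\nu$ in this collar, at most $-4\epsilon$ in the rest of $\Omega$, and at least $4\epsilon$ elsewhere. Put $N=\{\rho_0<\epsilon\}$.

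\smallskip\noindent\emph{The enlargements.} Choose $h\in C^\infty(\partial\Omega)$ with $h\geq0$ and $\{h>0\}=\Gamma$. Let $\Psi_s$ be the flow of the field $\vartheta_0(\nu)h(x)n(x)$, where $\vartheta_0\geq0$ is supported in $(-3\epsilon,3\epsilon)$ and equals $1$ on $[-\epsilon,\epsilon]$. For small $s\geq0$,
\[
\Omega_s:=\Psi_s(\Omega)=\Omega\cup\{x+\nu n(x):x\in\Gamma,\ 0\leq\nu<sh(x)\}\,.
\]
The function $\rho_s=\rho_0\circ\Psi_s^{-1}$ defines $\Omega_s$ and equals $\nu-sh(x)$ near $\partial\Omega$. For $s>0$, the domain $\Omega_s$ is an enlargement. Only the connectedness condition at the edge of $\Gamma$ needs a comment. It holds for the neighborhoods $\{x\in U',\ |\nu|<\epsilon'\}$ with $U'\cap\Gamma$ connected, and such $U'$ exist because the edge is smooth. We set $M_\tau=\Omega_{\tau^3}$.

\smallskip\noindent\emph{An extension operator.} There is a bounded linear map $\cE$, defined on the pairs $(v,\sigma)\in H^r(\Omega)\times H^{r-1}(\T^d)$ with $\Div v=\sigma$ in $\Omega$ and taking values in $H^r(\T^d)$, such that
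\[
\cE(v,\sigma)=v\quad\text{in }\Omega\,,\qquad\Div\cE(v,\sigma)=\sigma\quad\text{in }N\,.
\]
To construct it, let $Ev$ be a Sobolev extension of $v$, and multiply $\sigma-\Div Ev$ by a cutoff which equals $1$ on $N$ and is supported in $\{\rho_0<2\epsilon\}$. The product vanishes in $\Omega$. Subtract multiples of fixed bump functions supported in $\{2\epsilon<\rho_0<3\epsilon\}$ so that the integral over each component of the shell $\{0<\rho_0<3\epsilon\}$ becomes zero. By Bogovski\u{\i}'s theorem, in the form given in \cite{CM}, a mean-zero function in $H^{r-1}$ supported in the closure of a bounded connected Lipschitz domain is the divergence of an $H^r$ field supported in the same closure, and this field depends on the function linearly and boundedly. We add these fields to $Ev$.

\smallskip\noindent\emph{The force.} Let $K\subset\Gamma$ be a compact set with nonempty interior which contains the supports of $u_0\cdot n$ and $B_0\cdot n$. Fix a smooth function $\beta\geq0$ on $\partial\Omega$, supported in $K$ and not identically zero. Given $\sigma\in H^{r-1}(\T^d)$ and $g\in H^r(\T^d)$, solve
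\begin{equation}\label{eq:neumann}
\Delta p=\sigma\quad\text{in }\Omega_s\,,\qquad\nabla p\cdot\nabla\rho_s=g+c\,\beta\circ\Psi_s^{-1}\quad\text{on }\partial\Omega_s\,,
\end{equation}
where $c$ is the unique constant for which this Neumann problem is solvable. Define
\[
\cT_s(\sigma,g)=(\Psi_s^\sharp)^{-1}\cE\bigl(\Psi_s^\sharp\nabla p,\ \det(D\Psi_s)\,\sigma\circ\Psi_s\bigr)\,.
\]
Pulled back to $\Omega$, the problem \eqref{eq:neumann} has coefficients which are smooth in $s$. Hence the linear maps $\cT_s\colon H^{r-1}\times H^r\to H^r$ are uniformly bounded and strongly continuous in $s$. Since $N\subset\Psi_s(N)$, we have
\begin{equation}\label{eq:T}
\cT_s(\sigma,g)=\nabla p\quad\text{in }\Omega_s\,,\qquad\Div\cT_s(\sigma,g)=\sigma\quad\text{in }N\,.
\end{equation}

\smallskip\noindent\emph{A system on the torus.} Let $\kappa(t)=\tau^3\kappa_1(t/\tau)$, where $\kappa_1\colon[0,1]\to[0,1]$ is smooth, equal to $0$ near $0$, and equal to $1$ near $1$. Put $\rho(t,x)=\rho_{\kappa(t)}(x)$. The functions $\rho$, $\partial_t\rho$, and $\partial_t^2\rho$ are bounded in every $C^k(\T^d)$, uniformly in $\tau$. For the Els\"asser variables $Z^\pm=u\pm B$ on $\T^d$, consider
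\begin{equation}\label{eq:ambient}
\partial_tZ^\pm+Z^\mp\cdot\nabla Z^\pm=-\cT_{\kappa(t)}\bigl(\sigma(Z),g(Z)\bigr)\,,\qquad Z^\pm(0)=\cE(u_0\pm B_0,0)\,,
\end{equation}
where
\[
\sigma(Z)=-\partial_i(Z^+)^j\,\partial_j(Z^-)^i\,,\qquad g(Z)=\partial_t^2\rho+(Z^++Z^-)\cdot\nabla\partial_t\rho+(Z^+)^i(Z^-)^j\partial_i\partial_j\rho\,.
\]
The force is the same for both signs, and its $H^r$ norm is at most $C(1+\|Z\|_{H^r}^2)$.

We solve \eqref{eq:ambient} by Schauder's theorem. Consider the pairs $w=(w^+,w^-)$ with $\|w\|_{L^\infty H^r}\leq R$ and $\|\partial_tw\|_{L^\infty H^{r-1}}\leq R'$, which form a compact convex subset of $C([0,\tau];H^{r-1})$. Map $w$ to the solution $Z$ of the linear problem obtained by replacing $Z$ with $w$ in the transporting field and in the force. If $\tau R\leq1$, then \eqref{eq:transport} gives $\|Z\|_{L^\infty H^r}\leq C_0(\|Z(0)\|_{H^r}+C\tau(1+R^2))$. The set is thus invariant if $R=C_0(\|Z(0)\|_{H^r}+1)$, if $\tau$ is small, and if $R'$ is large in terms of $R$. If $w_k\to w$ in this set, then the forces converge weakly in $H^r$ at each time, so every limit point of the images solves the linear problem for $w$. By uniqueness, the map is continuous. A fixed point solves \eqref{eq:ambient} and belongs to $C([0,\tau];H^r)\cap C^1([0,\tau];H^{r-1})$. It is bounded in $H^r$ independently of $\tau$.

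\smallskip\noindent\emph{The divergence.} By \eqref{eq:T} and the choice of $\sigma$, we have $(\partial_t+Z^\mp\cdot\nabla)\Div Z^\pm=0$ in $N$. Also $\Div Z^\pm(0)=0$ in $N$. For small $\tau$, the backward trajectories issuing from $M_\tau$ remain in $N$, so $\Div Z^\pm=0$ in $[0,\tau]\times M_\tau$. In $\Omega$ the force is a gradient. Adding and subtracting the two equations, we see that $u=(Z^++Z^-)/2$ and $B=(Z^+-Z^-)/2$ solve \eqref{eq:mhd} in $\Omega$.

\smallskip\noindent\emph{The wall condition.} Let $a^\pm=\partial_t\rho+Z^\pm\cdot\nabla\rho$, which are $C^1$ functions of $(t,x)$. By \eqref{eq:ambient} and \eqref{eq:neumann},
\[
(\partial_t+Z^\mp\cdot\nabla)a^\pm=g(Z)-\nabla p\cdot\nabla\rho=0\qquad\text{on }\partial\Omega_{\kappa(t)}\setminus\Psi_{\kappa(t)}(K)\,.
\]
The fields $\tilde Z^\mp=Z^\mp-a^\mp\nabla\rho/|\nabla\rho|^2$ satisfy $\partial_t\rho+\tilde Z^\mp\cdot\nabla\rho=0$. Hence their trajectories through the moving boundary stay on it, and their speed is bounded by a constant $c_0$ independent of $\tau$. Set
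\[
\cU_t=\{x\in\partial\Omega_{\kappa(t)}:\dist(x,K)>\tau+c_0t\}\,.
\]
For small $\tau$, this set is disjoint from $\Psi_{\kappa(t)}(K)$ and contains $\Sigma$. A trajectory of $\tilde Z^\mp$ which is in $\cU_t$ at time $t$ was in $\cU_{t'}$ at every earlier time $t'$, and along it
\[
\Bigl|\frac{d}{dt}a^\pm\Bigr|=\Bigl|a^\mp\,\frac{\nabla\rho\cdot\nabla a^\pm}{|\nabla\rho|^2}\Bigr|\leq C|a^\mp|\,.
\]
Moreover, $a^\pm(0)=(u_0\pm B_0)\cdot n=0$ on $\cU_0$. Gr\"onwall's inequality, applied to the supremum of $|a^+|+|a^-|$ over $\{(t',x):t'\leq t,\ x\in\cU_{t'}\}$, gives $a^\pm(t)=0$ on $\cU_t$.

On $\Sigma$, the nonnegative function $h$ vanishes together with its gradient, so $\partial_t\rho=0$ and $\nabla\rho=n$ there. This proves \eqref{eq:wall}. At $t=\tau$ we have $\partial_t\rho\equiv0$. Thus $u(\tau)$ and $B(\tau)$ are tangent to $\partial M_\tau$ outside the compact set $\partial M_\tau\setminus\cU_\tau$, which is disjoint from $\overline\Omega$. Let $\vartheta$ be a cutoff equal to $0$ near this set and to $1$ near $\overline\Omega$. Then $\vartheta u(\tau)$ and $\vartheta B(\tau)$ are the required extensions, since their divergences are $\nabla\vartheta\cdot u(\tau)$ and $\nabla\vartheta\cdot B(\tau)$.
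\end{proof}

For Lemma~\ref{lem:match}, we need a version of the Poincar\'e lemma with compact supports.

\begin{lemma}[Removing sources]\label{lem:div}
Let $\omega'$ be a connected, relatively open subset of $\overline M$. If $\sigma\in H^r(M)$ has compact support in $\omega'$ and $\int\sigma=0$, then $\sigma=\Div g$ for a tangent field $g\in H^r(M)$ with compact support in $\omega'$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:div}]
Cover $\supp\sigma$ by finitely many coordinate cubes and half-cubes in $\omega'$ whose union is connected. Using a partition of unity, and smooth bumps in the overlaps to transfer mass, write $\sigma$ as a sum of mean-zero functions, each supported in one chart. By the Piola transform, we may then assume that $\sigma$ is compactly supported in $(0,1)^d$ or in $(0,1)^{d-1}\times[0,1)$. Fix $\beta\in C_c^\infty((0,1))$ with $\int\beta=1$, and set
\[
\sigma_0=\sigma\,,\qquad\sigma_k=\beta(x_k)\int_0^1\sigma_{k-1}\,dx_k\,,\qquad g^k=\int_0^{x_k}(\sigma_{k-1}-\sigma_k)\,dx_k\,,\qquad1\leq k\leq d\,.
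\]
Then $\sigma_d=0$, so $\Div g=\sigma$. The field $g$ is in $H^r$, has compact support in the chart, and satisfies $g^d=0$ on $\{x_d=0\}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:match}]
Suppose that $Q$ is smooth and curl-free on $\overline M$, and that $Q=\nabla q$ in $O$. We claim that $q$ extends to a smooth function on $\overline M$. Indeed, each point of $\overline O$ has a neighborhood in $\overline M$ on which $Q$ has a smooth potential and whose intersection with $O$ is connected. After adding a constant, this potential agrees with $q$ on the intersection. A partition of unity then gives the extension, which we still denote by $q$. The field $Q-\nabla q$ vanishes on $\overline O\supset\Gamma$, so its restriction to $\Omega$ belongs to $\cQ$. By \eqref{eq:flux}, every tangent field $b\in H^r(M)$ which equals $B_0-B_1$ in $\Omega$ therefore satisfies
\begin{equation}\label{eq:pairing}
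\int_Mb\cdot Q=\int_Mb\cdot\nabla q=-\int_Mq\Div b\,.
\end{equation}

Let $b$ be the difference of the given extensions. Apply \eqref{eq:pairing} with $Q=0$ and with $q$ the indicator function of a component of $O$. We find that $\Div b$ has zero integral over each component of $\omega$. Lemma~\ref{lem:div} provides a tangent field $g_1\in H^r$, compactly supported in $\omega$, with $\Div(b-g_1)=0$.

Applied to $b-g_1$, the identity \eqref{eq:pairing} shows that $b-g_1$ is orthogonal to every $Q\in\cH$ which is a gradient in $O$. By de~Rham's theorem, these are precisely the $Q\in\cH$ which are orthogonal to all divergence-free fields in $C_c^\infty(O)$. Since $\cH$ is finite-dimensional, there is a divergence-free $g_2\in C_c^\infty(O)$ with $b-g_1-g_2\perp\cH$. Thus $b-g_1-g_2\in L_0$, and we add $g_1+g_2$ to the extension of $B_1$. Its divergence then equals that of the extension of $B_0$.
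\end{proof}

\subsection{Second step: linear control near a return flow}\label{ss:second}
From here on, $M$ and $\omega$ are as in Theorem~\ref{th:interior}, and $\omega_0$ is an open ball whose closure lies in $\omega\cap M$. The following lemma is a divergence-free variant of the constructions of Coron \cite{Coron} and Glass \cite{Glass}.

\begin{lemma}[Return flow]\label{lem:return}
There exist $\bar f\in C_c^\infty((0,1)\times\omega_0;\R^d)$, a cover of $\overline M$ by relatively open sets $U_1,\ldots,U_m$, and nondegenerate closed intervals $I_1,\ldots,I_m\subset(0,1)$, such that the flow $\Phi_t$ of $\bar u=P\bar f$ satisfies $\Phi_t(\overline{U_l})\subset\omega$ for $t\in I_l$.
\end{lemma}

Note that $\bar u$ is smooth, divergence-free, and tangent, that it vanishes for $t=0,1$, and that it is curl-free outside $\omega_0$. Put $\bar y=(\bar u,0)$ and
\[
X^s=PH^s\times PH^s\,,\qquad X_0^s=PH^s\times P_0H^s\,.
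\]
For pairs of fields $y=(v,b)$ and $y'=(v',b')$, define
\begin{align*}
\cN(y,y')&=\Bigl(P[v\cdot\nabla v'-b\cdot\nabla b'],\ P_0[v\cdot\nabla b'-b\cdot\nabla v'+b'\Div v-v'\Div b]\Bigr)\\
Ly&=\Bigl(P[\bar u\cdot\nabla v+(\nabla\bar u)^Tv],\ P_0[\bar u\cdot\nabla b-b\cdot\nabla\bar u]\Bigr)\,,
\end{align*}
where $((\nabla\bar u)^Tv)^i=v^j\partial_i\bar u^j$. For $y\in X^r$, we have
\begin{equation}\label{eq:linearization}
\cN(\bar y,y)+\cN(y,\bar y)=Ly+(P\cJ v,0)\,,\qquad(\cJ v)^i=v^j(\partial_j\bar u^i-\partial_i\bar u^j)\,,
\end{equation}
and $\cJ v$ is supported in $\overline{\omega_0}$. We study the linear system
\begin{equation}\label{eq:linear}
\partial_ty+Ly+\cN(W,y)=G\,,\qquad t\in[0,1]\,,
\end{equation}
where $W=(W_1,W_2)$ is a given pair of tangent fields with
\[
\tn{W}:=\|W\|_{L^\infty H^r}+\|(\Div W_1,\Div W_2)\|_{L^\infty H^r}\leq1\,.
\]
In the rest of Section~2, implicit constants depend only on $M$, $\omega$, $r$, and the choices made for them.

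\begin{lemma}[The linear evolution]\label{lem:evolution}
Given $G\in L^\infty(0,1;X^r)$ and a value $y(t_0)\in X^r$, the system \eqref{eq:linear} has a solution $y\in C([0,1];X^r)$. It is unique in $L^\infty(0,1;X^r)$, and
\begin{equation}\label{eq:linear:bound}
\|y\|_{L^\infty H^r}+\|\partial_ty\|_{L^\infty H^{r-1}}\lesssim\|y(t_0)\|_{H^r}+\|G\|_{L^\infty H^r}\,.
\end{equation}
If $W=0$, the same holds with $r-1$ in place of $r$. The solution operators $S_W(t,t')$ of the homogeneous system satisfy $S_W(t,t')y-y\in X_0^r$ for all $y\in X^r$.
\end{lemma}

We call $F$ an \emph{admissible control} if $F=(Pf,\Div A)$, where $f\in L^\infty H^r$ and $A\in L^\infty H^{r+1}$ are supported in a compact subset of $\omega$, and $A$ is antisymmetric with $An=0$ on $\partial M$. Such an $F$ takes values in $X_0^r$.

\begin{lemma}[Approximate right inverse]\label{lem:approx}
There is a linear map $\cC_W$ from $X_0^r$ to admissible controls such that
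\begin{equation}\label{eq:approx}
\|\cC_W\eta\|_{L^\infty H^r}\lesssim\|\eta\|_{H^r}\,,\qquad\Bigl\|\eta-\int_0^1S_W(0,t)(\cC_W\eta)(t)\,dt\Bigr\|_{H^r}\lesssim\tn{W}\,\|\eta\|_{H^r}\,.
\end{equation}
\end{lemma}

\begin{proposition}[Linear controllability]\label{prop:linear}
There exists $\delta_0\in(0,1]$ with the following property. Assume that $\tn{W}\leq\delta_0$, that $y_0,y_1\in X^r$ satisfy $y_1-y_0\in X_0^r$, and that $R\in L^\infty(0,1;X_0^r)$. Then there is a unique $\eta\in X_0^r$ for which the solution of \eqref{eq:linear} with $G=R+\cC_W\eta$ and $y(0)=y_0$ satisfies $y(1)=y_1$. Moreover,
\begin{equation}\label{eq:control:bound}
\|\eta\|_{H^r}+\|y\|_{L^\infty H^r}+\|\partial_ty\|_{L^\infty H^{r-1}}\lesssim\|y_0\|_{H^r}+\|y_1\|_{H^r}+\|R\|_{L^\infty H^r}\,.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
By Duhamel's formula, $y(1)=y_1$ is equivalent to
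\[
\int_0^1S_W(0,t)(\cC_W\eta)(t)\,dt=S_W(0,1)y_1-y_0-\int_0^1S_W(0,t)R(t)\,dt\,.
\]
By the last assertion of Lemma~\ref{lem:evolution}, the right side belongs to $X_0^r$, and the left side defines an operator from $X_0^r$ to itself. If $\delta_0$ is small, \eqref{eq:approx} shows that this operator is within $1/2$ of the identity, so it has an inverse of norm at most $2$. The bound \eqref{eq:control:bound} follows from \eqref{eq:linear:bound} and \eqref{eq:approx}.
\end{proof}

We now prove the three lemmas.

\begin{proof}[Proof of Lemma~\ref{lem:return}]
Let $\cV=\{Pf:f\in C_c^\infty(\omega_0;\R^d)\}$. We first show that the values at $x$ of the fields in $\cV$ span $\R^d$ if $x\in M$, and span $T_x\partial M$ if $x\in\partial M$. For $x\in\omega_0$, it is enough to use divergence-free $f$. Now let $x\notin\omega_0$, and let $a$ be a vector, tangent to $\partial M$ if $x\in\partial M$, which is orthogonal to all these values.

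Denote by $q_\sigma$ the mean-zero solution of $\Delta q_\sigma=\sigma-|M|^{-1}\int\sigma$ with $\partial_nq_\sigma=0$. By $W^{2,2d}$ regularity, the functional $\sigma\mapsto a\cdot\nabla q_\sigma(x)$ is bounded on $L^{2d}(M)$. It is therefore given by integration against a function $\Lambda\in L^1(M)$, and
\begin{equation}\label{eq:green}
\int_M\Lambda\,\Delta\phi=a\cdot\nabla\phi(x)\qquad\text{for all }\phi\in C^\infty(\overline M)\text{ with }\partial_n\phi=0\,.
\end{equation}
In particular, $\Lambda$ is harmonic in the connected set $M\setminus\{x\}$. For $f\in C_c^\infty(\omega_0;\R^d)$, we have $Pf=f-\nabla q_{\Div f}$ and $f(x)=0$, so $\int\Lambda\Div f=-a\cdot Pf(x)=0$. Thus $\Lambda$ is constant in $\omega_0$, and by analyticity it is constant in $M\setminus\{x\}$. The left side of \eqref{eq:green} then vanishes. Choosing $\phi$ with $\nabla\phi(x)=a$, we conclude that $a=0$.

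Consider the group generated by the flows of the fields in $\cV$. By the spanning property and the inverse function theorem, its orbits in $M$ are open in $M$, and its orbits in $\partial M$ are open in $\partial M$. The orbits are therefore $M$ and the components of $\partial M$, and all of them meet $\omega$. Hence each point of $\overline M$ has a neighborhood whose closure is mapped into $\omega$ by a finite composition of such flows. Choose a finite cover $U_1,\ldots,U_m$ by these neighborhoods. For $l=1,\ldots,m$ in turn, let $\bar u$ run the flows belonging to $U_l$, vanish during an interval $I_l$, and then undo those flows. Each flow is run by multiplying the corresponding field by a smooth bump in time, the bumps having disjoint supports in $(0,1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:evolution}]
For any pair $y=(v,b)$, write $y^\pm=v\pm b$, and set $V^\pm=\bar u+W^\pm$. The operator $P-P_0$ maps $L^2$ boundedly into $H^r$. Hence \eqref{eq:linear} can be written as
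\[
\partial_ty^\pm+P(V^\mp\cdot\nabla y^\pm)=(\cK y)^\pm+G^\pm\,,
\]
where $\cK(t)$ collects the terms of order zero and those involving $P-P_0$, and is uniformly bounded on $X^r$.

Let $V\in H^r$ be tangent and $z\in PH^r$, and extend $n$ smoothly to $\overline M$. As in \cite{Temam}, we have $(I-P)(V\cdot\nabla z)=\nabla\pi$, where
\[
\Delta\pi=\partial_iV^j\partial_jz^i\quad\text{in }M\,,\qquad\partial_n\pi=-z\cdot(V\cdot\nabla n)\quad\text{on }\partial M\,.
\]
The boundary condition is obtained by differentiating $z\cdot n=0$ along $V$. It follows that
\[
\|(I-P)(V\cdot\nabla z)\|_{H^r}\lesssim\|V\|_{H^r}\|z\|_{H^r}\,.
\]
Consequently, the system
\begin{equation}\label{eq:auxiliary}
\partial_ty^\pm+V^\mp\cdot\nabla y^\pm=(I-P)(V^\mp\cdot\nabla Py^\pm)+(\cK Py)^\pm+G^\pm\,,
\end{equation}
posed for unconstrained fields in $H^r$, is a bounded perturbation of two transport equations. By \eqref{eq:transport}, Picard iteration, and Gr\"onwall's inequality, it has a solution in $C([0,1];H^r)$ which is unique in $L^\infty H^r$ and satisfies \eqref{eq:linear:bound}.

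The field $\zeta=(I-P)y^\pm$ solves $\partial_t\zeta+(I-P)(V^\mp\cdot\nabla\zeta)=0$ and vanishes at $t_0$. Since $\frac{d}{dt}\|\zeta\|_{L^2}^2=\int(\Div V^\mp)|\zeta|^2$, it vanishes at all times. Thus $y$ takes values in $X^r$ and solves \eqref{eq:linear}. Conversely, any solution of \eqref{eq:linear} in $L^\infty X^r$ solves \eqref{eq:auxiliary}, which gives uniqueness. If $W=0$, the coefficients are smooth, and the argument applies unchanged in $H^{r-1}$, since $r-1>1$. Finally, the second components of $Ly$ and $\cN(W,y)$ belong to $L_0$, so $(I-P_0)b$ is constant in time when $G=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
Write $\delta=\tn{W}$. Let $\chi_1,\ldots,\chi_m$ be a smooth partition of unity on $\overline M$ with $\supp\chi_l\subset U_l$. For $\eta=(\eta_1,\eta_2)\in X_0^r$, put
\[
\eta^l=\bigl(P(\chi_l\eta_1),\ \Div(\chi_l\cR\eta_2)\bigr)\in X_0^r\,,
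\]
so that $\sum_l\eta^l=\eta$ and $\|\eta^l\|_{H^r}\lesssim\|\eta\|_{H^r}$. Fix $l$, and set
\[
y^l(t)=S_W(t,0)\eta^l\,,\qquad\tilde y^l(t)=S_0(t,0)\eta^l\,,\qquad\theta=(\theta_1,\theta_2)=y^l-\tilde y^l\,.
\]
All three take values in $X_0^r$, with norms $\lesssim\|\eta\|_{H^r}$.

\smallskip\noindent\emph{The unperturbed piece is localized.} Define $\alpha$ and $A$ by
\[
\alpha(t)\circ\Phi_t=(D\Phi_t)^{-T}\chi_l\eta_1\,,\qquad A(t)\circ\Phi_t=D\Phi_t\,(\chi_l\cR\eta_2)\,(D\Phi_t)^T\,.
\]
We claim that
\begin{equation}\label{eq:explicit}
\tilde y^l=(P\alpha,\Div A)\,.
\end{equation}
The field $\alpha$ is annihilated by $\partial_t+\bar u\cdot\nabla+(\nabla\bar u)^T$, and this operator maps gradients to gradients. Hence $P\alpha$ solves the first equation. Next, $\Phi_t$ is a volume-preserving diffeomorphism of $\overline M$, so pushing forward by it commutes with the divergence of antisymmetric tensors and preserves the condition $An=0$. Thus $b=\Div A$ belongs to $L_0$ and satisfies $b(t)\circ\Phi_t=D\Phi_t\,b(0)$, that is, $\partial_tb+\bar u\cdot\nabla b-b\cdot\nabla\bar u=0$. This proves \eqref{eq:explicit}. In particular, $\alpha(t)$, $A(t)$, and $\curl\tilde y^l(t)$ are supported in $\Phi_t(\supp\chi_l)$.

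\smallskip\noindent\emph{The perturbed piece is almost localized.} Choose a smooth function $\xi_0$ which vanishes near $\supp\chi_l$ and equals $1$ outside $U_l$, and set $\xi(t)=\xi_0\circ\Phi_t^{-1}$. We claim that
\begin{equation}\label{eq:leak}
\|\theta\|_{L^\infty H^{r-1}}+\|\xi\theta\|_{L^\infty H^r}\lesssim\delta\|\eta\|_{H^r}\,.
\end{equation}
We have $\theta(0)=0$ and $\partial_t\theta+L\theta=-\cN(W,y^l)$, and the right side is $\lesssim\delta\|\eta\|_{H^r}$ in $H^{r-1}$. The first bound in \eqref{eq:leak} therefore follows from Lemma~\ref{lem:evolution} with $W=0$.

For the second bound, we take the curl of \eqref{eq:linear}, which removes the projections. With $V^\pm=\bar u+W^\pm$, a solution $y$ of the homogeneous system satisfies
\[
(\partial_t+V^\mp\cdot\nabla)\curl y^\pm=\cL_0^\pm y+\cL_W^\pm y\,.
\]
Here $\cL_0^\pm$ is a first order differential operator whose coefficients are smooth and depend only on $\bar u$. The expression $\cL_W^\pm y$ consists of products of $\nabla W$ with $\nabla y$ and of first derivatives of $y\Div W_i$, so $\|\cL_W^\pm y\|_{H^{r-1}}\lesssim\delta\|y\|_{H^r}$. Subtracting the equations for $y^l$ and $\tilde y^l$, we get
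\[
(\partial_t+V^\mp\cdot\nabla)\curl\theta^\pm=-W^\mp\cdot\nabla\curl(\tilde y^l)^\pm+\cL_0^\pm\theta+\cL_W^\pm y^l\,.
\]
The first term on the right loses a derivative, but it vanishes on the support of $\xi$. Since $\partial_t\xi+\bar u\cdot\nabla\xi=0$, the functions $k^\pm=\xi\curl\theta^\pm$ solve
\begin{equation}\label{eq:k}
(\partial_t+V^\mp\cdot\nabla)k^\pm=(W^\mp\cdot\nabla\xi)\curl\theta^\pm+\xi\cL_0^\pm\theta+\xi\cL_W^\pm y^l\,,\qquad k^\pm(0)=0\,.
\end{equation}
The first and third terms on the right are $\lesssim\delta\|\eta\|_{H^r}$ in $H^{r-1}$, while
\[
\|\xi\cL_0^\pm\theta\|_{H^{r-1}}\lesssim\|\xi\theta\|_{H^r}+\|\theta\|_{H^{r-1}}\,.
\]
The fields $\xi\theta^\pm$ are tangent, and their divergences are $\nabla\xi\cdot\theta^\pm$. Hence \eqref{eq:divcurl} and the first bound in \eqref{eq:leak} give, with $k=(k^+,k^-)$,
\begin{equation}\label{eq:xi:theta}
\|\xi\theta\|_{H^r}\lesssim\|k\|_{H^{r-1}}+\|\theta\|_{H^{r-1}}\lesssim\|k\|_{H^{r-1}}+\delta\|\eta\|_{H^r}\,.
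\end{equation}
Applying \eqref{eq:transport} with $s=r-1$ to \eqref{eq:k}, we obtain
\[
\|k(t)\|_{H^{r-1}}\lesssim\delta\|\eta\|_{H^r}+\int_0^t\|k(t')\|_{H^{r-1}}\,dt'\,.
\]
Gr\"onwall's inequality and \eqref{eq:xi:theta} complete the proof of \eqref{eq:leak}.

\smallskip\noindent\emph{The control.} Define
\begin{equation}\label{eq:error}
E^l=\bigl(P(\xi\theta_1),\ \Div(\xi\cR\theta_2)\bigr)=\bigl(P(\xi\theta_1),\ \xi\theta_2+(\cR\theta_2)\nabla\xi\bigr)\,.
\end{equation}
Since $\cR$ gains a derivative, \eqref{eq:leak} implies $\|E^l\|_{L^\infty H^r}\lesssim\delta\|\eta\|_{H^r}$. On the other hand, by \eqref{eq:explicit},
\[
y^l-E^l=\Bigl(P\bigl[\alpha+(1-\xi)\theta_1\bigr],\ \Div\bigl[A+(1-\xi)\cR\theta_2\bigr]\Bigr)\,.
\]
Both brackets are supported in $\Phi_t(\overline{U_l})$, which lies in $\omega$ for $t\in I_l$. The second bracket is antisymmetric, belongs to $H^{r+1}$, and annihilates $n$ on $\partial M$. Choose smooth functions $\gamma_l(t)$ supported in $I_l$ with $\int\gamma_l=1$. Then
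\begin{equation}\label{eq:C}
\cC_W\eta=\sum_{l=1}^m\gamma_l\,(y^l-E^l)
\end{equation}
is an admissible control and satisfies the first bound in \eqref{eq:approx}. Since $S_W(0,t)y^l(t)=\eta^l$, we have
\[
\eta-\int_0^1S_W(0,t)(\cC_W\eta)(t)\,dt=\sum_{l=1}^m\int_0^1\gamma_l(t)S_W(0,t)E^l(t)\,dt\,,
\]
which gives the second bound.
\end{proof}

\subsection{Third step: the nonlinear problem}\label{ss:third}
\begin{proof}[Proof of Theorem~\ref{th:interior}]
By Section~\ref{ss:setup}, we may assume \eqref{eq:small}. Set $y_i=(Pu_i,PB_i)$ for $i=0,1$, and
\[
y_*(t)=\bigl((1-t)(I-P)u_0+t(I-P)u_1,\ (I-P)B_0\bigr)\,.
\]
Since $B_0-B_1\in L_0$, we have $y_1-y_0\in X_0^r$ and $(I-P)B_0=(I-P)B_1$. The components of $y_*$ are tangent gradients with divergence in $H^r$, so $\|y_*\|_{L^\infty H^{r+1}}\lesssim\varepsilon$. We look for a solution of the form
\[
(u,B)=\bar y+y_*+y\,,\qquad y=(v,b)\in C([0,1];X^r)\,,\qquad y(0)=y_0\,,\qquad y(1)=y_1\,.
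\]
Any such pair is tangent, joins the data, and has the divergences stated in the theorem.

For $w\in L^\infty(0,1;X^r)$, put
\[
W=y_*+w\,,\qquad R_w=-\cN(\bar y+W,y_*)-\cN(y_*,\bar y)\,.
\]
The divergence of $W$ is that of $y_*$, so $\tn{W}\lesssim\varepsilon+\|w\|_{L^\infty H^r}$. If $\tn{W}\leq1$, then $R_w$ takes values in $X_0^r$ and $\|R_w\|_{L^\infty H^r}\lesssim\varepsilon$. Hence there is a constant $C_1$ such that, whenever $\tn{W}\leq\delta_0$, the trajectory $y=\Theta(w)$ given by Proposition~\ref{prop:linear} with $R=R_w$ belongs to
\[
\cY=\bigl\{y\in C([0,1];X^{r-1}):\|y\|_{L^\infty H^r}+\|\partial_ty\|_{L^\infty H^{r-1}}\leq C_1\varepsilon\bigr\}\,.
\]
For small $\varepsilon$, every $w\in\cY$ gives $\tn{W}\leq\delta_0$. Thus $\Theta$ maps $\cY$ to itself. The set $\cY$ is convex, and it is compact in $C([0,1];H^{r-1})$ by the theorems of Rellich and Arzel\`a--Ascoli.

To see that $\Theta$ is continuous, let $w_j\to w$ in $\cY$. The corresponding parameters $\eta$ are bounded in $X_0^r$. The trajectories $\Theta(w_j)$, and the functions $y^l$ and $\tilde y^l$ which enter \eqref{eq:error} and \eqref{eq:C}, are bounded in $L^\infty H^r\cap W^{1,\infty}H^{r-1}$. Along a subsequence, the parameters converge in $H^{r-1}$ to some $\eta\in X_0^r$, and the trajectories converge in $C([0,1];H^{r-1})$. Since $w_j\to w$ uniformly, we can pass to the limit in the linear equations which they satisfy. By the uniqueness in Lemma~\ref{lem:evolution}, the limits of $y^l$ and $\tilde y^l$ are $S_W(t,0)\eta^l$ and $S_0(t,0)\eta^l$. Therefore the limit of $\Theta(w_j)$ solves \eqref{eq:linear} with $G=R_w+\cC_W\eta$ and joins $y_0$ to $y_1$. By the uniqueness in Proposition~\ref{prop:linear}, this limit is $\Theta(w)$.

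Schauder's theorem now gives a fixed point $y=\Theta(y)$, which belongs to $C([0,1];X^r)$ by Lemma~\ref{lem:evolution}. Write the corresponding control as $(P\tilde f,\Div A)$, and set $Y=(u,B)=\bar y+y_*+y$. By bilinearity and \eqref{eq:linearization},
\[
\cN(Y,Y)=\cN(\bar y,\bar y)+Ly+(P\cJ v,0)+\cN(y_*+y,y)-R_y\,,
\]
and so
\begin{equation}\label{eq:final}
\partial_ty+\cN(Y,Y)=\bigl(P[\bar u\cdot\nabla\bar u+\cJ v+\tilde f],\ \Div A\bigr)\,.
\end{equation}
As $u$ and $B$ are tangent, we have $(u\wedge B)n=0$ on $\partial M$, and hence $\Div(u\wedge B)\in L_0$. By \eqref{eq:wedge}, the second component of $\cN(Y,Y)$ is therefore $\Div(u\wedge B)$ itself. Since $\partial_tB=\partial_tb$, the second component of \eqref{eq:final} is the second equation in \eqref{eq:forced}. For the first component, we use $P\partial_tu=P\partial_t\bar f+\partial_tv$ and $\bar u\cdot\nabla\bar u=\cJ\bar u+\frac12\nabla|\bar u|^2$ to obtain
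\[
P\bigl[\partial_tu+u\cdot\nabla u-B\cdot\nabla B-f\bigr]=0\,,\qquad f=\partial_t\bar f+\cJ(\bar u+v)+\tilde f\,.
\]
This is the first equation in \eqref{eq:forced}, with $\nabla p\in L^\infty H^{r-1}$. The field $f$ belongs to $L^\infty H^r$ and is supported in a compact subset of $\omega$. The proofs of Theorems~\ref{th:interior} and~\ref{th:main} are complete.
\end{proof}

\section{Proof of Proposition~\ref{prop:counter}}\label{sec:counter}
Let $\vartheta$ be a smooth function with compact support in the unit disk which equals $1$ near the origin. With $\nabla^\perp=(-\partial_2,\partial_1)$, set
\[
u_0=\nabla^\perp(\vartheta x_2)\,,\qquad B_0=\nabla^\perp\bigl(\vartheta\,(x_1)_+^{r+3/4}\bigr)\,.
\]
The function $(x_1)_+^{r+3/4}$ is locally in $H^{r+1}$, so these fields are in $H^r(\Omega)$, and they satisfy \eqref{eq:data}. Near the origin, $u_0=(-1,0)$ and $B_0^1=0$.

Suppose that a solution exists, and consider it on the line $x_2=0$, for small $t$ and $x_1$. The second component of \eqref{eq:induction} reads $\partial_tB^2+\partial_1(u^1B^2-u^2B^1)=0$. Since $u^2=B^2=0$ for $x_1\leq0$, the function $\phi(t,x_1)=\int_0^{x_1}B^2(t,s,0)\,ds$ satisfies
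\[
\partial_t\phi+u^1\partial_1\phi=u^2B^1\,,\qquad\phi(t,0)=0\,,\qquad\phi(0,x_1)=(x_1)_+^{r+3/4}\,.
\]
The field $B$ is $C^1$ in $(t,x)$ and $B_0^1(0)=0$, so $|B^1|\leq C(t+|x_1|)$. By the Sobolev embedding, $u^2(t,\cdot,0)$ is bounded in $C^{r-9/8}$. As it vanishes for $x_1\leq0$, we get $|u^2|\leq C|x_1|^{r-9/8}$.

Near $(t,x_1)=(0,0)$ we have $u^1\leq-1/2$. Hence the characteristic which starts at a small $x_1=a>0$ stays in $[0,a]$ until it reaches $0$, at a time no later than $2a$. Integrating along it, we obtain
\[
a^{r+3/4}\leq C\,a\cdot a^{r-9/8}\cdot a=Ca^{r+7/8}\,,
\]
which is false for small $a$. \qed

\end{document}
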